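\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Res}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\title{Ohm's law for monochromatic arms\\ in 2D critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many sites of a critical percolation configuration must be recolored to
create $k$ disjoint black crossings of a planar domain? On the triangular
lattice of mesh $\delta$, we prove that the answer is
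$(\frac12+o(1))\Res k^2$ throughout the range $1\ll k\ll1/\delta$, where
$\Res$ is the electrical resistance (extremal distance) of the domain. The
optimal crossings converge to the lines of electric current. In particular,
the Hamming distance to the monochromatic $k$-arm event at radius $N$ is
$\frac{k^2}{4\pi}\log N$, to leading order in $k$. For bond percolation on
$\mathbb Z^2$, with a unit penalty for shared edges, we prove the same law at
every density of paths, without using conformal invariance.
\end{abstract}

\section{Introduction}

Color each site of the triangular lattice black or white by tossing a fair
coin. This is critical site percolation: neither color has an infinite cluster,
but both form connections at every scale. Smirnov \cite{Smi} proved that its
scaling limit is conformally invariant. One consequence \cite{SW} is that the
probability of seeing $k\ge2$ disjoint arms up to distance $N$, with prescribed
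colors that are not all equal, is $N^{-\alpha_k+o(1)}$ with
$\alpha_k=(k^2-1)/12$.

Arms of a single color are harder to study, because no interface tells us where
they are. Beffara and Nolin \cite{BN} showed that they have their own exponents
$\alpha'_k$, and that $\alpha_k<\alpha'_k<\alpha_{k+1}$. The backbone exponent
$\alpha'_2$ was computed by Nolin, Qian, Sun and Zhuang \cite{NQSZ}; see also
\cite{MW}. Cai \cite{Cai} recently determined $\alpha'_3$ and gave a spectral
description of the higher exponents.

These results measure how \emph{unlikely} it is to see $k$ disjoint black arms.
One can also ask how \emph{far} a typical configuration is from having them,
that is, how many white sites must be turned black. For $k=1$ this is critical
first-passage percolation. The answer is of order $\log N$ \cite{CCD}, it has
Gaussian fluctuations \cite{KZ}, and Yao \cite{Yao} found the constant
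$1/(2\sqrt3\pi)$ from the nesting of $\mathrm{CLE}_6$. For larger $k$ it is a
minimum-cost flow problem in a random network (see \cite{Ald} for such problems
in another setting). The paths compete for the same bottlenecks, and adding one
path may reroute all the others, so they cannot be explored one at a time.

In this paper we solve this problem to leading order for large $k$. Critical
percolation turns out to behave like a uniform conducting sheet of conductivity
exactly $1$. The number of sites to recolor is the Dirichlet energy of a current
of intensity $k$, and the optimal paths follow that current. Thus a
combinatorial optimization on a single sample computes the Riemann map of the
domain. We are not aware of earlier results on this regime.

\section{Background}

\subsection{The setting}

Until Section \ref{sec:Z2} we work with critical site percolation on the
triangular lattice $\delta\mathbb T$ of mesh $\delta$. A site is sometimes
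identified with its closed hexagon.

A \emph{quad} $Q$ is the image of a rectangle $[a,a']\times[b,b']$ under a
homeomorphism of the plane, called a \emph{chart}. It has a left, a right, a
bottom and a top side. It is \emph{polygonal} if the chart is piecewise affine.
We write $Q^\perp$ for the same set with the roles of the two pairs of sides
exchanged. We write $Q'\succ Q$ if, in a common chart, $Q'$ extends strictly
beyond $Q$ on the left and on the right, and $Q$ extends strictly beyond $Q'$ at
the top and at the bottom. So $Q'$ is harder to cross than $Q$, with room to
spare, and $Q^\perp\succ Q'^\perp$.

There is a unique $\Res(Q)>0$ such that a conformal or anticonformal map takes
$Q$ onto $[0,\Res(Q)]\times[0,1]$, respecting the sides. We call $\Res(Q)$ the
\emph{resistance} of $Q$, and we denote by $u_Q$ the imaginary part of this map.
The level lines of $u_Q$ are the lines of current from left to right. We have
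$\Res(Q^\perp)=1/\Res(Q)$. In a fixed chart, $\Res$ depends continuously on
$a,a',b,b'$, by Rad\'o's theorem \cite{Pom}. A \emph{rectangle} will be a
Euclidean rectangle in any direction, viewed as a quad. Its resistance is its
length (from left to right) divided by its width.

\begin{definition}
A \emph{crossing} of $Q$ is a simple curve in $Q$, drawn on the edges of the
lattice, which joins the left side to the right side and meets them only at its
ends. Its \emph{sites} are the endpoints of the edges that it uses wholly or
partly; they may have any color. For a finite family $\Gamma$ of crossings or
circuits, the \emph{load} $f_x$ is the number of its members having $x$ as a
site. The family is \emph{disjoint} if all loads are at most $1$. Its black and
white \emph{costs} are
\[
c(\Gamma)=\sum_x\bigl(f_x-\one_{x\text{ is black}}\bigr)_+,\qquad
c^*(\Gamma)=\sum_x\bigl(f_x-\one_{x\text{ is white}}\bigr)_+ .
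\]
We let $T_k(Q)$ be the minimum of $c(\Gamma)$ over disjoint families of $k$
crossings of $Q$, and $X_k(Q)\le T_k(Q)$ the minimum over all families of $k$
crossings. The white version of $T_k$ is $T_k^*$.
\end{definition}

Thus $T_k(Q)$ is the least number of sites that must be turned black to create
$k$ disjoint black crossings. The relaxed quantity $X_k$ is only a tool.

Besides Menger's theorem, we use its elementary counterpart: the least number of
white sites on a path between two sets equals the largest number of disjoint
white sets separating them. We also use three facts about critical percolation.

\begin{enumerate}
\item \emph{Box crossings.} The cost of the cheapest crossing of a $3s\times s$
rectangle has an exponential tail, uniformly in $s/\delta$ large. Indeed, a cost
of $j$ forces $j$ disjoint white paths across a slightly modified rectangle, and
the Russo--Seymour--Welsh and BK inequalities apply \cite{Gri}.

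\item \emph{Six arms.} There are $C,\eta>0$ such that, for $r<s$ and $r/\delta$
large, the probability that an annulus of radii $r$ and $s$ is crossed by six
disjoint arms, each of one color and not all of the same color, is at most
$C(r/s)^{2+\eta}$ \cite{SW,Nol}.

\item \emph{Rotation invariance.} Let $\omega$ be percolation on
$\delta\mathbb T$, and $\omega'$ percolation on the image of $\delta\mathbb T$
under a fixed rotation. They can be coupled so that, for all $Q'\succ Q$ and
either color, the probability that one of them has a crossing of $Q'$ of that
color while the other has no such crossing of $Q$ tends to $0$ with $\delta$.
This expresses, through Skorokhod's theorem, that they have the same
quad-crossing limit; see \cite{Smi,CN}, \cite{SS} and \cite[Section 2.3]{GPS}.
\end{enumerate}

Items 2 and 3 are used only in Section \ref{sec:square}. Item 1 gives an upper
bound of the right order. Let $B(z,r)=z+[-r,r]^2$, and let $A(z,r)$ be the
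closure of $B(z,2r)\setminus B(z,r)$.

\begin{lemma}\label{lem:apriori}
\textup{(i)} For each quad $Q$ there is $C$ such that $\EE[T_k(Q)^2]\le Ck^4$
whenever $k\delta\le1/C$.

\textup{(ii)} There is a universal $C_0$ such that the least cost of $h$
disjoint circuits around $z$ in $A(z,r)$ has $L^2$ norm at most $C_0h^2$
whenever $h\delta\le r/C_0$. In that range, it is at most $C_0h^2$ with
probability tending to $1$ as $h\to\infty$.
\end{lemma}

\begin{proof}
Fix a polygonal corridor that passes through $Q$ from left to right. Divide it
lengthwise into $k$ lanes whose widths and mutual distances are at least a
constant times $1/k$. Each lane can be crossed by chaining together crossings of
$O(k)$ rectangles as in item 1. So $T_k(Q)$ is at most a sum of $k$ independent
variables, each of $L^2$ norm $O(k)$. This gives (i). The same construction in
$A(z,r)$ gives a sum with mean $O(h^2)$ and variance $O(h^3)$, hence (ii).
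\end{proof}

\subsection{A duality relation}

Two lattice curves that intersect have a common site, and that site has the
wrong color for one of the two costs. More generally, let $\Gamma$ and
$\Gamma^*$ be families with loads $f_x$ and $g_x$. Whatever the color of $x$,
\begin{equation}\label{eq:young}
f_xg_x\le\bigl(f_x-\one_{x\text{ is black}}\bigr)_+
+\bigl(g_x-\one_{x\text{ is white}}\bigr)_+
\qquad\text{provided }\min(f_x,g_x)\le1 .
\end{equation}
The number of intersecting pairs in $\Gamma\times\Gamma^*$ is at most
$\sum_xf_xg_x$. In particular,
\begin{equation}\label{eq:cross}
X_k(Q)+T^*_m(Q^\perp)\ge km .
\end{equation}
Linear programming duality provides a converse.

\begin{lemma}\label{lem:dual}
Let $Q'\succ Q$ and let $k\delta$ be small enough. For every coloring there is a
family $\Gamma^*$ of $m\ge0$ crossings of $Q'^\perp$, not necessarily disjoint,
such that
\[
T_k(Q)\le km-c^*(\Gamma^*)\qquad\text{and}\qquad
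c^*(\Gamma^*)\le km\le T_{2k}(Q').
\]
\end{lemma}

\begin{proof}
Choose $Q'\succ Q_2\succ Q_1\succ Q$ in the common chart. Let $G$ be the graph
formed by the edges contained in $Q_1$. Its sources are its sites to the left of
$Q$, and its sinks are its sites to the right of $Q$. Let $T^G_k$ be the least
number of white sites on $k$ disjoint paths of $G$ from sources to sinks. For
small $\delta$ we have $T_j(Q)\le T_j^G\le T_j(Q')$ for all $j$, and these
numbers are finite for $j\le2k$.

Replace each site $x$ by an arc $x^-\to x^+$ of capacity $1$ and cost
$t_x=\one_{x\text{ is white}}$. Encode the adjacencies, and the connections to a
global source $s$ and a global sink $s'$, by arcs of infinite capacity and zero
cost. By the duality theorem for minimum-cost flows \cite[Chapter 9]{AMO},
\begin{equation}\label{eq:LP}
T_k^G=\max_\pi\Bigl\{k\,\pi(s')-\sum_x\bigl(\pi(x^+)-\pi(x^-)-t_x\bigr)_+\Bigr\},
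\end{equation}
where $\pi$ ranges over integer potentials with $\pi(s)=0$ that do not increase
along arcs of infinite capacity. Take an optimal $\pi$ and put $m=\pi(s')$.
Since $T_k^G\ge0$, we have $m\ge0$.

For $1\le i\le m$, the set $K_i=\{x:\pi(x^-)<i\le\pi(x^+)\}$ meets every path
from a source to a sink. So the hexagons outside $K_i$ do not connect the left
and right sides of $Q_2$. By planar duality, those of $K_i$ connect its bottom
and top. Hence $K_i$ contains the sites of a crossing of $Q'^\perp$. These $m$
crossings form a family $\Gamma^*$ with loads at most $(\pi(x^+)-\pi(x^-))_+$,
and therefore $0\le T^G_k\le km-c^*(\Gamma^*)$. Finally, using the same $\pi$ in
\eqref{eq:LP} with $2k$ in place of $k$ gives $T^G_{2k}\ge km+T_k^G\ge km$.
\end{proof}

\subsection{Statement of the results}

For a family $\Gamma$ of crossings of $Q$, let $\psi_\Gamma(z)$ be the number of
them that pass strictly below $z$. Our main result is the following.

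\begin{theorem}\label{thm:ohm}
Let $Q$ be a quad. As $k\to\infty$ and $\delta\to0$ with $k\delta\to0$,
\begin{equation}\label{eq:ohm}
\frac{T_k(Q)}{k^2}\longrightarrow\frac{\Res(Q)}2\qquad\text{in }L^1 .
\end{equation}
Moreover, if $\Gamma$ is any family achieving $T_k(Q)$, then $\psi_\Gamma/k$
converges in probability to $u_Q$, uniformly on compact subsets of the interior
of $Q$.
\end{theorem}

Some condition on $k\delta$ is needed, since there is no room for $k$ disjoint
crossings when $k\delta$ is large. The theorem covers in particular the case
where one first lets $\delta\to0$ and then $k\to\infty$.

Now take $\delta=1$. Let $T_k(n,N)$ be the least number of sites that must be
turned black to create $k$ disjoint black arms across $\{n<|z|\le N\}$. We
always take $n$ large enough, depending on $k$, for this to be possible.

\begin{theorem}\label{thm:arms}
There is a sequence $\eps_k\to0$ such that, for each $k$ and each such $n$,
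almost surely
\[
(1-\eps_k)\frac{k^2}{4\pi}\le\liminf_{N\to\infty}\frac{T_k(n,N)}{\log N}
\le\limsup_{N\to\infty}\frac{T_k(n,N)}{\log N}\le(1+\eps_k)\frac{k^2}{4\pi}.
\]
\end{theorem}

To leading order in $k$, the monochromatic $k$-arm event thus has probability
$N^{-k^2/12}$, by \cite{BN}, and lies at distance $\frac{k^2}{4\pi}\log N$ from
a typical configuration.

For bond percolation on $\delta\mathbb Z^2$ at $p=1/2$ we let paths share edges,
at a price. If $t(\gamma)$ is the number of closed edges of $\gamma$, and
$|\gamma\cap\gamma'|$ the number of edges common to $\gamma$ and $\gamma'$, put
\[
V_k(Q)=\min\Bigl\{\sum_it(\gamma_i)+\sum_{i<j}|\gamma_i\cap\gamma_j|\ :\
\gamma_1,\dots,\gamma_k\text{ are crossings of }Q\Bigr\}.
\]

\begin{theorem}\label{thm:Z2}
The conclusions of Theorem \ref{thm:ohm} hold for $V_k(Q)$ and its optimal
families as $k\to\infty$ and $\delta\to0$, with no relation between $k$ and
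$\delta$.
\end{theorem}

For instance, sending $\rho n$ paths across a square of side $n$ in
$\mathbb Z^2$ costs $(\rho^2/2+o(1))n^2$, for every $\rho>0$ and every
orientation of the square. The proof uses only self-duality, independence and
item 1. In particular it does not rely on the recently announced proof of
Cardy's formula on $\mathbb Z^2$ (see the introduction of \cite{OAI}).

These results concern the leading order in $k$. We obtain no rate of
convergence, and for fixed $k\ge2$ we neither compute the limit in Theorem
\ref{thm:arms} nor prove that it exists. Self-duality is essential to the
argument, which therefore does not treat site percolation on $\mathbb Z^2$.

\section{The cost of many crossings}

\subsection{From squares to the Dirichlet energy}

The constant $\frac12$ has a simple origin. In a square, each of $h$ horizontal
paths meets each of $h$ vertical paths. Making the former black and the latter
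white therefore costs at least $h^2$ in total. If the two tasks have the same
law, each costs at least $h^2/2$ on average. At a small enough scale, a cheap
family of many crossings looks like a family of parallel segments, so this bound
integrates to the Dirichlet energy. Lemma \ref{lem:dual} then turns the lower
bound for white paths into the matching upper bound for black paths.

The idea that self-duality determines an effective conductivity is due to Keller
\cite{Kel} and Dykhne \cite{Dyk}; see \cite{LK} for nonlinear media. Our
localization argument is a version of the blow-up method of Fonseca and M\"uller
\cite{FM}. The difficulty here is that the medium is critical: half of the sites
are free, and the paths are many lattice steps apart.

The statement about squares is the next proposition. Its proof, which uses the
scaling limit, is postponed to Section \ref{sec:square}.

\begin{proposition}\label{prop:square}
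If $R$ is a rectangle with $\Res(R)>1$ and $h\ge1$ is fixed, then
\[
\liminf_{\delta\to0}\EE\bigl[X_h(R)\wedge h^2\bigr]\ge h^2/2 .
\]
\end{proposition}

Let $\mathcal F$ be the countable set of rectangles
$e^{i\theta}([x,x']\times[y,y'])$ with $\theta,x,x',y,y'$ rational and
$x'-x>y'-y$. Call a sequence $(\delta_n,k_n)$ \emph{admissible} if
$k_n\to\infty$ and $k_n\delta_n\to0$. Call it \emph{balanced} if in addition,
for all $R\in\mathcal F$ and all rational $a>0$,
\begin{equation}\label{eq:balanced}
\liminf_{n\to\infty}h_n^{-2}\,\EE\bigl[X_{h_n}(R)\wedge h_n^2\bigr]\ge\tfrac12
\qquad\text{at mesh $\delta_n$, where }h_n=\lfloor ak_n\rfloor .
\end{equation}

\begin{proposition}\label{prop:liminf}
Let $(\delta_n,k_n)$ be balanced. Let $\Gamma_n$ be a random family of $m_n$
crossings of $Q$ at mesh $\delta_n$, such that $m_n/k_n$ and $c(\Gamma_n)/k_n^2$
are tight. Every subsequence has a further subsequence, and a coupling, for
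which the following hold almost surely. The ratio $m_n/k_n$ has a limit $b$, the
functions $\psi_{\Gamma_n}/k_n$ converge locally uniformly inside $Q$ to a
function $u$, and
\begin{equation}\label{eq:liminf}
\lim_n\frac{c(\Gamma_n)}{k_n^2}\ge\frac{b^2}2\Res(Q).
\end{equation}
If equality holds, then $u=b\,u_Q$.
\end{proposition}

\begin{proof}
Write $Q$ as the image of $[0,1]^2$ under a chart, and let $\Omega$ be the image
of $(0,1)\times(-1,2)$. Each crossing divides $\Omega$ into an upper and a lower
part. So $u_n=\psi_{\Gamma_n}/k_n$ is defined on $\Omega$. It equals $0$ below
$Q$ and $m_n/k_n$ above $Q$. Let $\nu_n$ be the measure giving mass
$k_n^{-2}(f_x-\one_{x\text{ is black}})_+$ to each site $x$, where $f_x$ is the
load of $\Gamma_n$.

\emph{Step} 1. We extract limits. Each of the following countably many random
sequences is tight:
\begin{itemize}
\item $m_n/k_n$, the measures $\nu_n$, and the values of $u_n$ at rational
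points of $\Omega$;
\item $k_n^{-2}$ times the least white cost of $\lfloor ak_n\rfloor$ disjoint
circuits in $A(z,r)$, for rational $z,r,a$;
\item $k_n^{-2}(X_h(R)\wedge h^2)$ with $h=\lfloor ak_n\rfloor$, for
$R\in\mathcal F$ and rational $a$.
\end{itemize}
After passing to a subsequence, Skorokhod's theorem lets us couple the
configurations so that all of them converge almost surely. Let $\nu$ be the weak
limit of $\nu_n$. Its total mass is the left-hand side of \eqref{eq:liminf}. The
limits in the second line are at most $C_0a^2$, by Lemma \ref{lem:apriori}. Call
$Y(R,a)$ the limits in the third line. They satisfy
\begin{equation}\label{eq:Y}
0\le Y(R,a)\le a^2,\qquad \EE\,Y(R,a)\ge a^2/2,
\end{equation}
and they are independent for disjoint closed rectangles.

\emph{Step} 2. We show that $u_n$ has a regular limit. Let $z$ and $r\le s$ be
rational with $B(z,2s)\subset\Omega$, and put
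$o(z,r)=\limsup_n\osc_{B(z,r)}u_n$. At least $k_n\osc_{B(z,r)}u_n$ members of
$\Gamma_n$ meet $B(z,r)$. Each of them reaches $\partial\Omega$, so it meets
every circuit around $z$ in $A(z,s)$. Apply \eqref{eq:young} to $\Gamma_n$ and to
the cheapest family of $\lfloor ak_n\rfloor$ disjoint such circuits, and sum
over the sites of $A(z,s)$. In the limit,
\[
a\,o(z,r)\le\nu(A(z,s))+C_0a^2 .
\]
Optimizing over $a$ gives
\begin{equation}\label{eq:osc}
o(z,r)^2\le4C_0\,\nu(A(z,s)).
\end{equation}
Sum \eqref{eq:osc} over $s=r,2r,4r,\dots$. Since $\nu$ is finite and no point
lies in more than two of these annuli, $o(z,r)\to0$ as $r\to0$, locally
uniformly in $z$. The $u_n$ converge at rational points, so they converge
locally uniformly in $\Omega$ to a continuous function $u$. By \eqref{eq:osc},
\begin{equation}\label{eq:osc2}
\bigl(\osc_{B(z,r)}u\bigr)^2\le4C_0\,\nu(B(z,3r))
\qquad\text{whenever }B(z,3r)\subset\Omega .
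\end{equation}

Integrating \eqref{eq:osc2} in $z$ over a compact set $K\subset\Omega$ gives
$\int_K|u(z+v)-u(z)|^2\,dz=O(|v|^2)$. Hence $u\in H^1_{\rm loc}(\Omega)$. Let
$\rho$ be the density of the absolutely continuous part of $\nu$. For almost
every $z$, the ratio of $\nu$ to area tends to $\rho(z)<\infty$ along shrinking
rectangles of bounded aspect ratio that contain $z$. At such points
\eqref{eq:osc2} gives $|u(w)-u(z)|=O(|w-z|)$. By Stepanov's theorem
\cite[3.1.9]{Fed}, $u$ is differentiable almost everywhere.

\emph{Step} 3. We prove that almost surely
\begin{equation}\label{eq:density}
\rho\ge\tfrac12|\nabla u|^2\qquad\text{almost everywhere in }\Omega .
\end{equation}
First let $R\in\mathcal F$ be contained in $\Omega$ and let $a$ be rational. We
claim that
\begin{equation}\label{eq:local}
\min_{\text{top of }R}u-\max_{\text{bottom of }R}u>a
\quad\Longrightarrow\quad \nu(R)\ge Y(R,a).
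\end{equation}
Put $h=\lfloor ak_n\rfloor$. Near $R$, the function $\psi=\psi_{\Gamma_n}$ is
constant on each face of the lattice. For large $n$ there is an integer $j$ such
that $\psi\le j$ on the faces meeting the bottom of $R$, and $\psi\ge j+h$ on
those meeting its top. For each $i$ with $j<i\le j+h$, the edges separating a
face where $\psi<i$ from a face where $\psi\ge i$ contain a crossing of $R$. The
load of these $h$ crossings at a site $x$ is at most the oscillation of $\psi$
over the faces around $x$, which is at most $f_x$. So $k_n^{-2}X_h(R)$ is at
most the $\nu_n$-mass of the $\delta_n$-neighborhood of $R$. As $R$ is closed,
\eqref{eq:local} follows.

Now fix rational numbers $\theta$, $\lambda>1$ and $a>0$. For
$r=1,\frac12,\frac13,\dots$, tile the plane by the grid of $\lambda r\times r$
rectangles in direction $\theta$ with a corner at the origin. Let
$R_r(z)\in\mathcal F$ be the tile containing $z$, and put
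\[
W_r(z)=r^{-2}\bigl(Y(R_r(z),ar)-\EE\,Y(R_r(z),ar)\bigr).
\]
These variables are centered and bounded by $a^2$, and their values on disjoint
tiles are independent. So the integral of $W_r$ over any fixed bounded set has
variance $O(r^2)$. Testing against product functions shows that $W_r\to0$ weakly
in $L^2(\mathrm{Leb}_\Omega\otimes\PP)$.

Let $\partial_1$ and $\partial_2$ be the derivatives in the directions
$e^{i\theta}$ and $ie^{i\theta}$. Consider the subset $E$ of the product space
on which
\[
\partial_2u(z)-\lambda|\partial_1u(z)|>a
\qquad\text{and}\qquad\lambda\rho(z)<a^2/2 .
\]
At almost every point of $E$, differentiability and \eqref{eq:local} give
$Y(R_r(z),ar)\le\nu(R_r(z))$ for small $r$. Together with \eqref{eq:Y}, this
yields
\[
\limsup_{r\to0}W_r(z)\le\lambda\rho(z)-a^2/2<0 .
\]
But $\int_EW_r\to0$. By Fatou's lemma, $E$ is a null set. Letting
$\theta,\lambda,a$ range over the rationals proves \eqref{eq:density}.

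\emph{Step} 4. Transport $u$ to $(0,\Res(Q))\times(0,1)$ by the conformal map,
which preserves the Dirichlet integral. The resulting function $v$ is continuous
up to the open bottom and top sides, where it equals $0$ and $b$. It is locally
absolutely continuous on almost every vertical line. By \eqref{eq:density} and
the Cauchy--Schwarz inequality,
\[
\nu(\mathbb C)\ge\frac12\int|\nabla v|^2\ge\frac12\int|\partial_yv|^2
\ge\frac{b^2}2\Res(Q).
\]
Equality forces $v(x,y)=by$.
\end{proof}

\begin{corollary}\label{cor:balanced}
The conclusions of Theorem \ref{thm:ohm} hold along every balanced sequence.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:apriori}, Proposition \ref{prop:liminf} applies to optimal
families, with $b=1$. So $T_{k_n}(Q)/k_n^2\ge\Res(Q)/2-o(1)$ in probability.

Next take $Q'\succ Q$, and let $\Gamma_n^*$ be the family of $m_n$ crossings of
$Q'^\perp$ given by Lemma \ref{lem:dual}. By Lemmas \ref{lem:apriori} and
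\ref{lem:dual}, both $m_n/k_n$ and $c^*(\Gamma^*_n)/k_n^2$ are tight. Apply
Proposition \ref{prop:liminf} with the colors exchanged. Along the resulting
subsequences,
\[
\limsup_n\frac{T_{k_n}(Q)}{k_n^2}\le b-\frac{b^2}{2\Res(Q')}\le\frac{\Res(Q')}2 .
\]
Letting $Q'$ tend to $Q$ proves \eqref{eq:ohm} in probability, and Lemma
\ref{lem:apriori} upgrades this to $L^1$. Equality therefore holds in
\eqref{eq:liminf} for optimal families, so every subsequential limit of
$\psi_{\Gamma_n}/k_n$ is $u_Q$.
\end{proof}

\subsection{Gluing crossings together}

It remains to show that every admissible sequence is balanced. We join disjoint
paths with Menger's theorem, as Beffara and Nolin do in \cite[Section 3.1]{BN}.

\begin{proof}[Proof of Theorem \ref{thm:ohm}]
\emph{Step} 1. We claim that for every rectangle $R$,
\begin{equation}\label{eq:iterated}
\limsup_{h\to\infty}\ \limsup_{\delta\to0}\ \sup_{z\in\mathbb C}
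\frac{\EE\,T_h(R+z)}{h^2}\le\frac{\Res(R)}2 .
\end{equation}
First omit the supremum. Enumerate $\mathcal F$ and take $k_n=n$. Choose
$\delta_n\le n^{-2}$ so that $\EE\,T_n(R)$ is within $1$ of its upper limit as
$\delta\to0$, and so small that
$\EE[X_h(R')\wedge h^2]\ge(\frac12-\frac1n)h^2$ for all $h\le n^2$ and the first
$n$ rectangles $R'$ of $\mathcal F$. This is possible by Proposition
\ref{prop:square}. The sequence is balanced, and Corollary \ref{cor:balanced}
gives the bound. To restore the supremum, apply this to a rectangle
$R^+\succ R$ close to $R$. For small $\delta$ we have $T_h(R+z)\le T_h(R^++z')$,
where $z'$ is a lattice point nearest to $z$.

\emph{Step} 2. Let $(\delta_n,k_n)$ be admissible; we drop the index $n$. Let
$R$ be a rectangle, which after rescaling has length $\ell$ and width $1$. Fix
integers $L\ge3$ and $h$, and put $p=\lceil k/h\rceil$ and $w=(1-1/L)/p$. Note
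that $\delta/w\to0$.

Place in $R$ a system of $p$ parallel strips of width $w$, evenly spaced and
away from the top and bottom. Cover each strip by a chain of
$\ell/((L-1)w)+O(1)$ rectangles of size $Lw\times w$. Consecutive rectangles
overlap in a square, and the chain sticks out of $R$ at both ends. At least
cost, create $h$ disjoint black crossings along each rectangle, and $h$ disjoint
black crossings of each square in the transverse direction.

A set of fewer than $h$ sites misses one member of each of these families. The
members that it misses link up into a black path along the whole chain. By
Menger's theorem, each chain now carries $h$ disjoint black crossings of $R$.
Different chains use different sites, so we have created $ph\ge k$ disjoint
black crossings. By \eqref{eq:iterated} at mesh $\delta/w$,
\[
\limsup_n\frac{\EE\,T_k(R)}{k^2}\le
\frac{\ell}{(L-1)(1-1/L)}\Bigl(\frac{L+1}2+\eps(h)\Bigr),
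\]
where $\eps(h)\to0$ as $h\to\infty$ for fixed $L$. Letting $h\to\infty$ and then
$L\to\infty$, we get
\begin{equation}\label{eq:upper}
\limsup_n k_n^{-2}\,\EE\,T_{k_n}(R)\le\Res(R)/2 .
\end{equation}

\emph{Step} 3. Let $R\in\mathcal F$ and $h_n=\lfloor ak_n\rfloor$. By
\eqref{eq:cross},
\[
X_{h_n}(R)\wedge h_n^2\ge h_n^2-T^*_{h_n}(R^\perp).
\]
The sequence $(\delta_n,h_n)$ is admissible and $\Res(R^\perp)<1$, so the white
version of \eqref{eq:upper} gives \eqref{eq:balanced}. Thus every admissible
sequence is balanced, and Corollary \ref{cor:balanced} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arms}]
\emph{Step} 1. Fix $M>1$. We show that
\begin{equation}\label{eq:annulus}
\lim_{k\to\infty}\ \limsup_{r\to\infty}\
\Bigl|\frac{\EE\,T_k(r,Mr)}{k^2}-\frac{\log M}{4\pi}\Bigr|=0 .
\end{equation}
An annular sector of angle $\beta<2\pi$ and ratio of radii $M'$ has resistance
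$(\log M')/\beta$ in the radial direction. Theorem \ref{thm:ohm}, with
$\beta\uparrow2\pi$ and $M'\downarrow M$, gives the upper bound.

For the lower bound, fix a large $p$. Place in the annulus $p$ disjoint
concentric rings, each with ratio of radii $e^w$, where $w=(\log M)/(p+1)$.
Cover each ring by two sectors of angle $\pi+w$, overlapping in two sectors of
angle $w$. Create $h$ disjoint \emph{white} crossings of each large sector in
the angular direction, and of each overlap in the radial direction. By Theorem
\ref{thm:ohm}, the mean number of recolored sites is at most
$p(\pi/w+2+o(1))h^2$, as $r\to\infty$ and then $h\to\infty$.

In a given ring, any four curves taken one from each family surround the origin.
So after the recoloring, every path across the annulus has at least $ph$ white
sites, and $k$ disjoint such paths have at least $kph$. Therefore
\[
\EE\,T_k(r,Mr)\ge kph-p\bigl(\pi/w+2+o(1)\bigr)h^2 .
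\]
Take $h=\lfloor k\log M/(2\pi p)\rfloor$. Let $r\to\infty$, then $k\to\infty$,
then $p\to\infty$. This proves \eqref{eq:annulus}.

\emph{Step} 2. Fix $M>2$ and a large $i_0=i_0(k,n,M)$. Suppose that
$M^I\le N<M^{I+1}$ with $I>i_0$. Let $D_i$ be the least cost of $k$ disjoint
black circuits around the origin in $\{M^i<|z|\le2M^i\}$. Then
\[
\sum_{i=i_0}^{I-1}T_k(M^i,M^{i+1})\le T_k(n,N)\le
C(i_0,M)+\sum_{i=i_0}^{I}\bigl(T_k(M^i,2M^{i+1})+D_i\bigr).
\]
The first inequality is clear. For the second, turn all sites up to radius
$2M^{i_0}$ black and create the arms and circuits counted in the sum. A set of
fewer than $k$ sites misses one member of each family, so Menger's theorem
applies as before.

For fixed $k$, the terms of each sum are finitely dependent and bounded in
$L^2$, and $\EE D_i\le Ck^2$ with $C$ universal, by the proof of Lemma
\ref{lem:apriori}. So each sum differs from its mean by $o(I)$ almost surely. By
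\eqref{eq:annulus}, all limit points of $T_k(n,N)/(k^2\log N)$ lie between
\[
\frac1{4\pi}-o_k(1)\qquad\text{and}\qquad
\frac{\log(2M)}{4\pi\log M}+\frac C{\log M}+o_k(1),
\]
where the error terms depend only on $k$ and $M$. Since $M$ is arbitrary, the
theorem follows.
\end{proof}

\section{The estimate for squares}\label{sec:square}

We now prove Proposition \ref{prop:square}. We must show that sharing sites
brings no advantage, and that $T_h$ is asymptotically invariant under a quarter
turn. Both facts rest on the following consequence of item 2.

\begin{lemma}\label{lem:shield}
Let $K$ be compact, $J\ge1$ and $\eps>0$. There is $r_0>0$ such that, for small
$\delta$, the following holds with probability at least $1-\eps$. For every set
$Z\subset K$ of at most $J$ points, there is a family of annuli such that:
\begin{itemize}
\item their outer discs are disjoint and have radius at most $\eps$;
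\item their inner discs cover the $r_0$-neighborhood of $Z$;
\item none of them is crossed by six arms as in item \textup2.
\end{itemize}
\end{lemma}

\begin{proof}
Given $s$, the probability that some annulus of radii $r$ and $s$ centered in
$K$ has six such arms is $O(r^{-2}(r/s)^{2+\eta})$ for small $\delta$. This
tends to $0$ with $r$. Starting from $s_J=\eps$, choose $r_i<s_i$ and
$s_{i-1}=r_i/10$ in decreasing order of $i$, so that this probability is at most
$\eps/J$ for each pair $(r_i,s_i)$, $1\le i\le J$. Put $r_0=r_1/2$.

Given $Z$, start with $Z'=Z$ and $i=1$. As long as two points of $Z'$ are within
distance $3s_i$, discard one of them and increase $i$ by one. This stops with
$i\le J$. At every stage $Z$ is within distance $r_i/2$ of $Z'$, because
$r_i/2+3s_i\le r_{i+1}/2$. Take the annuli of radii $r_i$ and $s_i$ centered at
the points of the final set $Z'$.
\end{proof}

\begin{lemma}\label{lem:overlap}
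If $Q'\succ Q$ and $h$ is fixed, then $\PP(T_h(Q)\le X_h(Q'))\to1$ as
$\delta\to0$.
\end{lemma}

\begin{proof}
Choose $Q'\succ Q_1\succ Q$. Let $\Gamma$ achieve $X_h(Q')$. Lemma
\ref{lem:dual} gives a family $\Gamma^*$ of $m$ crossings of $Q_1^\perp$ with
$T_h(Q)\le hm-c^*(\Gamma^*)$ and $hm\le T_{2h}(Q_1)$. Given a small $\eps$,
choose $J$ such that $hm\le J$ with probability at least $1-\eps$. Work on this
event and on that of Lemma \ref{lem:shield}.

Suppose that $X_h(Q')<T_h(Q)$. Then $c(\Gamma)+c^*(\Gamma^*)<hm$, although all
$hm$ pairs of curves intersect. By \eqref{eq:young}, some site $x$ has load at
least $2$ in both families. This site is within $\delta$ of both $Q'$ and $Q_1$,
so its distance to the ends of all the curves is bounded below.

Let $Z$ be the set of sites that contribute to either cost. It contains $x$ and
has at most $J$ points. Outside $Z$, the curves of $\Gamma$ are black and
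disjoint, and those of $\Gamma^*$ are white and disjoint. Each curve through $x$
crosses twice the annulus of Lemma \ref{lem:shield} that surrounds $x$. That
annulus then has four black and four white disjoint arms, a contradiction.
\end{proof}

\begin{lemma}\label{lem:sep}
Let $Q'\succ Q$ be polygonal, and fix $h$, $t$ and $\eps>0$. There is $\eta>0$
such that, for small $\delta$, the following holds with probability at least
$1-\eps$. If $T_h(Q')\le t$, then $Q$ has $h$ crossings at mutual distance at
least $\eta$, with at most $t$ white sites in total.
\end{lemma}

\begin{proof}
Choose $Q'\succ Q_1\succ Q$, and assume that $\eps$ is small compared with the
margins between these quads. Work on the event of Lemma \ref{lem:shield} with
$J=h+t$. Recolor at most $t$ sites to obtain a configuration $\tilde\omega$ with
$h$ disjoint black crossings of $Q'$. Colors now refer to $\tilde\omega$.

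Measure distances in $Q_1$ in the chart, which is bi-Lipschitz there, and let
$\eta'$ be much smaller than $r_0$. Let $\mathcal W$ be the part of $Q_1$ covered
by white hexagons. Let $W_0$ be the union of the bottom side and the components
of $\mathcal W$ that meet it. Inductively, let $W_{i+1}$ be the union of the
closed $\eta'$-neighborhood of $W_i$ in $Q_1$ and the components of $\mathcal W$
that meet this neighborhood.

Suppose that $W_{h-1}$ does not meet the top side. For each $i<h$, the boundary
of $W_i$ relative to $Q_1$ contains a curve from the left side to the right
side, and this curve is covered by black hexagons. These $h$ curves are $\eta'$
apart. Following them by lattice paths gives the required crossings of $Q$.

Suppose instead that $W_{h-1}$ meets the top. Then a curve joins the bottom and
top of $Q_1$ inside $\mathcal W$, except for at most $h-1$ gaps of length at most
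$\eta'$. Follow it by a lattice path $\gamma$. Let $Z$ consist of one point of
each gap and of the recolored sites, and take the annuli of Lemma
\ref{lem:shield}. They contain no recolored site. Keep those, at most $h-1$ in
number, whose inner disc contains a gap. Outside these inner discs, $\gamma$ is
white. If an end of $\gamma$ lies in one of the outer discs, shorten $\gamma$ so
that it no longer enters that disc.

Follow $\gamma$ until it first reaches one of the inner discs. Consider the
white arm along which it has just crossed the annulus, and the white arm along
which it crosses the annulus after its last visit to this disc. These two arms
are joined in the annulus by a path with at most one black site. Otherwise they
would be disjoint, each of the two sectors between them would contain two
disjoint black arms, and there would be six arms. Use this path as a shortcut,
and continue in the same way. Each annulus is used at most once.

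We obtain a path with at most $h-1$ black sites. It stays within $O(\eps)$ of
$Q_1$, and its ends are within $O(\eps)$ of the bottom and top of $Q_1$. So it
contains a crossing of $Q'^\perp$. That crossing must meet each of the $h$
disjoint black crossings of $Q'$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:rot}
In the coupling of item \textup3, for polygonal $Q'\succ Q$ and fixed $h$,
\[
\PP\bigl(T_h(Q;\omega')\le T_h(Q';\omega)\bigr)\longrightarrow1
\qquad\text{as }\delta\to0 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal S(h,t)$ be the statement that
$\PP(T_h(Q';\omega)\le t<T_h(Q;\omega'))\to0$ for all polygonal $Q'\succ Q$, for
both colors, and also with $\omega$ and $\omega'$ exchanged. Since $T_h(Q')$ is
tight, it suffices to prove $\mathcal S(h,t)$ for all $h$ and $t$. Item 3 gives
$\mathcal S(1,0)$.

First, \emph{if $\mathcal S(1,j)$ holds for all $j\le t$, then so does
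$\mathcal S(h,t)$}. Choose $Q'\succ Q_1\succ Q$ and apply Lemma \ref{lem:sep} to
$Q'\succ Q_1$. The $h$ crossings that it provides are $\eta$ apart. They are
therefore crossings of pairwise disjoint polygonal strips $P_1,\dots,P_h$, drawn
on a fixed fine grid in the chart, which run the length of $Q_1$ and stay away
from the top and bottom of $Q$. There are finitely many possible tuples of
strips, independently of $\delta$. For each tuple choose $P_i^-\prec P_i$ so
close to $P_i$ that the $P_i^-$ are disjoint and every crossing of $P_i^-$
contains a crossing of $Q$. Outside an event of probability $\eps+o(1)$, if
$T_h(Q';\omega)\le t$ then for one of the tuples
\[
T_h(Q;\omega')\le\sum_iT_1(P_i^-;\omega')\le\sum_iT_1(P_i;\omega)\le t .
\]

Second, \emph{$\mathcal S(t+1,0)$ implies $\mathcal S(1,t)$}. Again choose
$Q'\succ Q_1\succ Q$. If $T_1(Q;\omega')>t$, then by the counterpart of Menger's
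theorem and planar duality, $\omega'$ has $t+1$ disjoint white crossings of
$Q_1^\perp$. Outside an event of vanishing probability, $\omega$ then has $t+1$
disjoint white crossings of $Q'^\perp$, so that $T_1(Q';\omega)>t$.

Starting from $\mathcal S(1,0)$, we obtain in turn all $\mathcal S(h,0)$, all
$\mathcal S(1,t)$ and all $\mathcal S(h,t)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:square}]
Since $\Res(R)>1$, there are a rectangle $R_1$ and a square $S$ with
$R\succ R_1\succ S$. In item 3, use the quarter turn about the center of $S$. By
Lemmas \ref{lem:overlap} and \ref{lem:rot}, with probability tending to $1$,
\[
\max\bigl(T_h(S;\omega),\,T_h(S;\omega')\bigr)\le T_h(R_1;\omega)\le X_h(R;\omega).
\]
Rotating back and exchanging the colors shows that $T_h(S;\omega')$ has the law
of $T_h^*(S^\perp;\omega)$. Hence, by \eqref{eq:cross},
\[
2\,\EE\bigl[X_h(R)\wedge h^2\bigr]+o(1)\ge
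\EE\bigl[T_h(S)\wedge h^2+T_h^*(S^\perp)\wedge h^2\bigr]\ge h^2. \qedhere
\]
\end{proof}

\section{Bond percolation on the square lattice}\label{sec:Z2}

On $\mathbb Z^2$, a quarter turn exchanges the primal and dual models exactly.
Neither Section \ref{sec:square} nor the gluing argument is needed.

\begin{proof}[Proof of Theorem \ref{thm:Z2}]
Loads now count the curves that use an edge. The families that were white are
drawn on the dual lattice, each dual edge being identified with the edge that it
crosses. For a primal family with loads $f_e$ and a dual family with loads
$g_e$, put
\[
c(\Gamma)=\sum_e\Bigl[\binom{f_e}2+f_e\one_{e\text{ closed}}\Bigr],\qquad
c^*(\Gamma^*)=\sum_e\Bigl[\binom{g_e}2+g_e\one_{e\text{ open}}\Bigr].
\]
Then $V_k$ is the minimum of $c$ over families of $k$ crossings, and it replaces
both $T_k$ and $X_k$. Let $V_k^*$ be its dual version. Fix any sequence with
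$\delta_n\to0$ and $k_n\to\infty$.

The proofs of Proposition \ref{prop:liminf} and Corollary \ref{cor:balanced} use
independence, the fact that the cost increases with the loads, and four further
ingredients. We check these in turn. In the argument for \eqref{eq:local}, the
load of an edge in the level lines of $\psi$ is at most the jump of $\psi$ across
that edge, hence at most $f_e$.

\emph{Inequality \eqref{eq:young}} now holds for all loads, so the circuits in
Step 2 need not be disjoint. Indeed, on an open edge
\[
\binom f2+\binom g2+g-fg=\frac{(f-g)(f-g-1)}2\ge0,
\]
and the case of a closed edge is symmetric.

\emph{Lemma \ref{lem:apriori}} holds for small $\delta$ and all $k$. When
$k\delta\le1/C$ the proof is unchanged, since item 1 is valid on $\mathbb Z^2$.
Otherwise, take a deterministic family of order $1/\delta$ disjoint crossings,
each with $O(1/\delta)$ edges, and repeat each of them $O(k\delta)$ times. The
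cost is $O(\delta^{-2}(k\delta)^2)=O(k^2)$. Circuits are treated in the same
way, with $\delta/r$ in place of $\delta$.

\emph{Lemma \ref{lem:dual}} holds for small $\delta$ and all $k$. For each edge
$e$, introduce two nodes $e^-$ and $e^+$. Join both endpoints of $e$ to $e^-$,
and $e^+$ to both endpoints, by free arcs of infinite capacity. Join $e^-$ to
$e^+$ by parallel arcs of capacity $1$ and costs $t_e,t_e+1,t_e+2,\dots$, where
$t_e=\one_{e\text{ closed}}$ (see \cite[Chapter 14]{AMO}). A potential jump
$g\ge0$ across $e$ then contributes
\[
\sum_{j\ge0}(g-t_e-j)_+=\binom g2+g\one_{e\text{ open}}
\]
to the sum in \eqref{eq:LP}. This is exactly the dual cost. Each cut $K_i$
contains a dual crossing, and the rest of the proof is unchanged.

\emph{Property \eqref{eq:balanced}} holds for every sequence. Let
$R\in\mathcal F$, and let $R'$ be its image under the quarter turn about the
midpoint of an edge nearest to its center. This rotation maps the lattice onto
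its dual, so $V_h^*(R')$ has the same law as $V_h(R)$. Since $\Res(R)>1$, for
small $\delta$ every crossing of $R$ meets every dual crossing of $R'$. Thus
$V_h(R)+V_h^*(R')\ge h^2$ for every $h$, which gives
\[
\EE\bigl[V_h(R)\wedge h^2\bigr]\ge h^2/2 .
\]
The same argument applies to the dual model.

Proposition \ref{prop:liminf} and Corollary \ref{cor:balanced} therefore hold
along our sequence, and the theorem follows.
\end{proof}

\end{document}
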